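\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The optimal Steklov eigenvalue bound on high-dimensional manifolds with non-negative Ricci curvature and convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace*{-12mm}
\begin{abstract}
Let $M^{n+1}$ be a compact manifold with non-negative Ricci curvature whose boundary has principal curvatures at least $\kappa>0$. For all sufficiently large $n$, we prove that the first non-zero Steklov eigenvalue of $M$ exceeds $\frac{3n+1}{4n}\kappa$, and that this constant is optimal. The same sharp bound holds for every $n\geq2$ if the mean curvature of the boundary is at least a universal multiple of $\kappa$.
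\end{abstract}

\section{Introduction}

Throughout the paper, $(M^{n+1},g)$ is a smooth, compact, connected Riemannian manifold with boundary $\Sigma^n\neq\emptyset$ and outward unit normal $\nu$. A number $\sigma$ is a Steklov eigenvalue of $M$ if the problem
\begin{align}\label{steklov}
\begin{cases}
\Delta f=0 & \text{in }M\\
\frac{\partial f}{\partial\nu}=\sigma f & \text{on }\Sigma
\end{cases}
\end{align}
has a non-trivial solution. These eigenvalues form a sequence $0=\sigma_0<\sigma_1\leq\sigma_2\leq\dots$ tending to infinity, and $\sigma_1$ is the minimum of $\int_M|\nabla f|^2/\int_\Sigma f^2$ over functions with mean zero on $\Sigma$. An account of the subject can be found in \cite{CGGS24}.

\subsection{Escobar's lower bound and the problem of the best constant}

Suppose that $\Ric_g\geq0$ and that the principal curvatures $\kappa_i$ of $\Sigma$ are at least $\kappa>0$. For surfaces one then has the sharp inequality $\sigma_1\geq\kappa$, due to Payne \cite{Pay70} in the plane and to Escobar \cite{E97} in general. For $n\geq2$, Escobar obtained half of this bound from Reilly's formula \cite{Rei77}:

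\begin{known}[{\cite[Theorem 8]{E97}}]\label{thmA}
If $n\geq2$, then
\[
\Ric_g\geq0\text{ and }\kappa_i\geq\kappa>0\implies\sigma_1>\frac\kappa2 .
\]
\end{known}

He conjectured in \cite{E99} that $\frac\kappa2$ could be replaced by $\kappa$, and Xia and Xiong \cite{XX24} confirmed this when the sectional curvature is non-negative. Under the Ricci hypothesis alone the conjecture is false. Counterexamples obtained by deforming the Euclidean ball were given by Sun, Wang and Wang \cite{SWW26} in dimensions at least $100$, and by Girouard and H\'eli\`ere \cite{GH26} in dimension three. The problem is therefore to determine
\[
c_n:=\inf\Big\{\frac{\sigma_1}{\kappa}\ :\ (M^{n+1},g)\text{ satisfies }\Ric_g\geq0\text{ and }\kappa_i\geq\kappa>0\Big\}.
\]

Duncan and Kumar improved Theorem \ref{thmA} under its original hypotheses, by an amount depending on the geometry near $\Sigma$. Let $R$ be the rolling radius, that is, the distance between $\Sigma$ and its cut locus. For small $\delta\in(0,R)$, they define a quantity $E=E(\delta)$ as $\delta^{-1}$ plus an upper bound for the mean curvature of the parallel hypersurfaces within distance $\delta$ of $\Sigma$. The latter is explicit in terms of upper bounds for the $\kappa_i$ and for the sectional curvature.

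\begin{known}[{\cite[Theorem 1.2]{DK25}}]\label{thmB}
Under the hypotheses of Theorem \ref{thmA}, and with $F=2E-n\kappa$,
\[
\sigma_1\geq\frac\kappa2+\frac{-F+\sqrt{F^2+8n\kappa^2}}{8}.
\]
\end{known}

Their result contains a further term when the Ricci curvature is positive near $\Sigma$. Liu and Yang \cite{LY26} subsequently gave a bound between $\frac\kappa2$ and $\kappa$ in terms of a lower bound for the radial sectional curvature. Both estimates reduce to $\frac\kappa2$ as the auxiliary geometric data degenerate. In this paper we replace the leading term $\frac\kappa2$ by the optimal one, and so compute $c_n$, for all sufficiently large $n$.

\subsection{Overview of results}

Principal curvatures are taken with the sign for which they equal $1$ on the boundary of the unit ball, and $H=\kappa_1+\dots+\kappa_n$. We write
\[
h:=\min_\Sigma H .
\]
We call $\Lambda>0$ a \emph{collar bound} if $\Lambda^{-1}<R$ and the parallel hypersurfaces within distance $\Lambda^{-1}$ of $\Sigma$ have mean curvature at most $\Lambda$. Every sufficiently large number is a collar bound, and so is the quantity $E$ in Theorem \ref{thmB}. Our main result is the following.

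\begin{thm}\label{main}
There is a universal constant $H_0$, independent of the dimension, with the following property. Let $n\geq2$, and suppose that $(M^{n+1},g)$ satisfies:
\begin{enumerate}
\item $\Ric_g\geq0$ in $M$,
\item $\kappa_i\geq\kappa>0$ on $\Sigma$ for each $i$,
\item $n\geq H_0$, or more generally $h\geq H_0\kappa$.
\end{enumerate}
Then for any collar bound $\Lambda$,
\begin{align}\label{mainineq}
\sigma_1\geq\frac{3n+1}{4n}\,\kappa+\frac{h\kappa}{2880\Lambda}>\frac{3n+1}{4n}\,\kappa .
\end{align}
\end{thm}

The leading term in \eqref{mainineq} cannot be improved in any dimension, however large the mean curvature is assumed to be:

\begin{thm}\label{sharp}
Let $n\geq2$, $\vartheta>0$ and $H_1>0$. There is a smooth metric $g$ on the closed $(n+1)$-ball such that
\[
\Ric_g>0,\qquad\kappa_i\geq1,\qquad H\geq H_1\qquad\text{and}\qquad\sigma_1<\frac{3n+1}{4n}+\vartheta .
\]
\end{thm}

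The two theorems together give the best constant under Escobar's original hypotheses:

\begin{cor}\label{cor}
For every $n\geq H_0$ one has $c_n=\frac{3n+1}{4n}$, and the infimum is not attained.
\end{cor}

\begin{rmk}
The proof of Theorem \ref{main} is effective, but we have not computed $H_0$, and the value given by our estimates would be very large. In the finitely many dimensions $2\leq n<H_0$, Theorem \ref{sharp} still shows that $c_n\leq\frac{3n+1}{4n}$, but we prove the matching lower bound only when $h\geq H_0\kappa$. We do not know whether this assumption can be removed. For $n=1$, the formula gives the sharp constant of Payne and Escobar.
\end{rmk}

\begin{rmk}
With $\Lambda=E$, the second term in \eqref{mainineq} is at least a universal multiple of $n\kappa^2/E$, which is also the order of the second term in Theorem \ref{thmB} for large $E$. Theorem \ref{thmB} can still be the better estimate when the collar geometry is well controlled, for example on a Euclidean ball of large dimension.
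\end{rmk}

Section \ref{S2} contains a version of Reilly's inequality involving an arbitrary symmetric tensor, followed by an outline of the arguments. In Section \ref{S31} we study the auxiliary function from which our tensor is built. Theorem \ref{main} is proved in Section \ref{S32} and Theorem \ref{sharp} in Section \ref{S33}.

\section{A Reilly-type lemma and outline of the proofs}\label{S2}

Integrals are taken with respect to the Riemannian measures on $M$ and $\Sigma$, and vectors are identified with $1$-forms. For a symmetric $2$-tensor $S$, we write $|S|$ for the Hilbert--Schmidt norm, $\|S\|$ for the operator norm, and
\[
q(S):=(\tr S)^2-|S|^2 .
\]

\begin{lem}\label{reilly}
Suppose that $\Ric_g\geq0$ and $\kappa_i\geq1$. Let $S$ be a smooth symmetric $2$-tensor with $\int_M\tr S=0$, and let $z$ solve $\Delta z=-\tr S$ in $M$ with $z_\nu=0$ on $\Sigma$. Put
\[
T=(\tr S)g-S,\qquad Y=\nabla z,\qquad N=\nabla^2z+S .
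\]
Then
\begin{align}\label{reillyineq}
\int_\Sigma|Y|^2+\int_M\big(|N|^2+q(S)\big)\leq2\int_M\ip{\dv T}{Y}+2\int_\Sigma S(\nu,Y).
\end{align}
\end{lem}

\begin{proof}
Let $A_g$ be the second fundamental form of $\Sigma$. Since $z_\nu=0$, Reilly's formula \cite{Rei77} reads
\[
\int_Mq(\nabla^2z)=\int_M\Ric_g(Y,Y)+\int_\Sigma A_g(Y,Y),
\]
and the right-hand side is at least $\int_\Sigma|Y|^2$. As $N$ is trace-free,
\[
-|N|^2=q(N)=q(\nabla^2z)+2\ip{T}{\nabla^2z}+q(S).
\]
Now integrate $\ip{T}{\nabla^2z}$ by parts, and note that $T(\nu,Y)=-S(\nu,Y)$ on $\Sigma$.
\end{proof}

The rest of this section is motivation only. In \cite{E97} and \cite{DK25}, Reilly's formula is applied to the eigenfunction $u$ itself. We apply it to the function $z$ above, for a tensor $S$ depending linearly on $u$. Suppose that there were a weight $\omega$ with $\dv T=\frac38\omega\nabla u$ and $\int_M\omega^2|Y|^2\leq\frac83\int_\Sigma|Y|^2$, and that the last term in \eqref{reillyineq} vanished. The Cauchy--Schwarz inequality would then give
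\[
\int_M|\nabla u|^2\geq\frac83\int_Mq(S).
\]
We therefore look for $S$ such that, in addition, the right-hand side is at least $\frac{3n+1}{4n}\int_\Sigma u^2$.

We construct $S$ from the stress-energy tensor (cf.\ \cite{BE81}) of a critical point $V$ of the functional $\int_MV^{-1/2}(1+|\nabla V|^2)$. The weight is $\omega=V^{-1/2}(1-|\nabla V|^2)$. It is constant on the product of an interval with a closed manifold, and thin products of this kind are the local model for the examples in Theorem \ref{sharp}. In general the properties above hold only up to additional terms. Those involving $\nabla\omega$ are handled by Bochner's formula for $V$, which also produces a favourable boundary term proportional to $H$. The remaining errors have coefficients independent of $n$, and are absorbed once $H/\kappa$ is large.

Two features of this scheme have antecedents. Retaining the Hessian and mean curvature terms, and comparing boundary with interior integrals by means of a vector field, is the idea behind \cite{DK25}. The combination of Reilly's formula with a Pohozaev-type identity appears in \cite{XX24}.

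\section{Proofs of main results}

In Sections \ref{S31} and \ref{S32} we assume that $\Ric_g\geq0$ and $\kappa_i\geq\kappa$, and we fix a collar bound $\Lambda$. We rescale so that $\kappa=1$. In particular $h\geq n\geq2$.

\subsection{An auxiliary function}\label{S31}

For small $\eta>0$, let $V$ be the positive solution of
\begin{align}\label{Veq}
\Delta V=-\frac{1-|\nabla V|^2}{4V}\quad\text{in }M,\qquad V=\eta\quad\text{on }\Sigma .
\end{align}
To see that it exists, note that the equation for $v=V^{3/4}$ is $\Delta v=-\frac3{16}v^{-5/3}$. Let $\tau$ be the torsion function, so that $\Delta\tau=-1$ and $\tau|_\Sigma=0$. Then $\eta^{3/4}$ is a subsolution and $\eta^{3/4}+\eta^{-5/4}\tau$ is a supersolution, so there is a solution $v\geq\eta^{3/4}$ which is smooth up to the boundary. The comparison principle holds for this equation because its right-hand side is increasing in $v$.

We set
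\[
G=|\nabla V|^2,\qquad k=1-G,\qquad\omega=\frac{k}{\sqrt V},\qquad B=(\Delta V)\nabla V-\nabla^2V(\nabla V).
\]
By the definitions and \eqref{Veq},
\begin{align}\label{id1}
\nabla G=2(\Delta V)\nabla V-2B,\qquad B=\tfrac12\sqrt V\,\nabla\omega .
\end{align}
Bochner's formula gives $\dv B=(\Delta V)^2-|\nabla^2V|^2-\Ric_g(\nabla V,\nabla V)$. Where $G>0$, put $e=\nabla V/|\nabla V|$ and $V_{ee}=\nabla^2V(e,e)$. Then $\ip{B}{\nabla V}=G(\Delta V-V_{ee})$ and
\[
\dv B\leq(\Delta V)^2-V_{ee}^2\leq2\Delta V(\Delta V-V_{ee}).
\]
On $\Sigma$ we have $\nabla V=V_\nu\nu$ and $\Delta V-\nabla^2V(\nu,\nu)=HV_\nu$. Hence
\begin{align}\label{id2}
G\dv B\leq2\Delta V\ip{B}{\nabla V}\quad\text{in }M,\qquad\ip{B}{\nu}=HG\quad\text{on }\Sigma .
\end{align}

The next lemma rests on the classical $P$-function method; see \cite{Spe81,Mod85,FV10} for gradient bounds of this kind, and \cite{Wei71} for the function used in Step 3.

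\begin{lem}\label{bounds}
For all sufficiently small $\eta$ we have $0<k\leq1$ in $M$ and $V_\nu=-\sqrt G$ on $\Sigma$. The function $W:=\omega^{-2}=V/k^2$ satisfies
\[
W\leq h^{-1/2}\quad\text{in }M,\qquad W\geq\frac1{144\Lambda}\quad\text{on }\Sigma .
\]
In particular $k^2\leq144\Lambda\eta$ on $\Sigma$.
\end{lem}

\begin{proof}
\emph{Step 1: a barrier.} Let $t_0=\frac1{12\Lambda}$. Define $\phi(t)=t\big(1-\frac23\sqrt{t/t_0}\big)$ for $0\leq t\leq t_0$, and $\phi(t)=t_0/3$ for $t\geq t_0$. For $0<t<t_0$ and $s=\sqrt{t/t_0}$ we have $\phi'=1-s$ and
\[
\phi''+\frac{1-\phi'^2}{4\phi}=-\frac1{2t_0s}+\frac{2-s}{4t_0s(1-\frac23s)}=\frac1{12t_0(1-\frac23s)}\geq\Lambda .
\]
For $\eta<t_0/3$, choose $t_\eta$ with $\phi(t_\eta)=\eta$; then $t_\eta\leq3\eta$. Let $d$ be the distance to $\Sigma$. It is smooth on $\{d\leq t_0\}$ and satisfies $\Delta d\geq-\Lambda$ there. Thus $\phi(d+t_\eta)$ is a $C^{1,1}$ subsolution of \eqref{Veq} with the same boundary value as $V$, and so it lies below $V$. It follows that $-V_\nu\geq1-\sqrt{3\eta/t_0}>0$, and therefore
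\begin{align}\label{kbd}
k\leq2\sqrt{3\eta/t_0}=12\sqrt{\Lambda\eta}\quad\text{on }\Sigma .
\end{align}

\emph{Step 2: the minimum of $\omega$.} By \eqref{id1} and \eqref{id2}, $\omega_\nu>0$ on $\Sigma$, so the set where $\omega$ attains its minimum does not meet $\Sigma$. The same relations show that on $\{G>0\}$ we have $\Delta\omega+\ip{J}{\nabla\omega}\leq0$ for a smooth vector field $J$. If the minimum set were contained in $\{G>0\}$, the strong maximum principle would make it open, and hence all of $M$, which is impossible. So the minimum is attained at a point where $G=0$. This gives $\omega\geq(\max V)^{-1/2}$, that is, $k>0$ and $W\leq\max V$. The lower bound for $W$ on $\Sigma$ now follows from \eqref{kbd}.

\emph{Step 3: the maximum of $V$.} Since $\Delta(V^2)=2G-\frac k2\geq-\frac12$, we have $V^2\leq\eta^2+\frac\tau2$. The function $P=|\nabla\tau|^2+\frac{2}{n+1}\tau$ is subharmonic by Bochner's formula, so it attains its maximum on $\Sigma$. At such a point,
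\[
0\leq P_\nu=2|\tau_\nu|\Big(\frac n{n+1}-H|\tau_\nu|\Big).
\]
Hence $P\leq\frac{n^2}{(n+1)^2h^2}$ in $M$, and $\tau\leq\frac{n}{2h^2}\leq\frac1{2h}$. Thus $V^2\leq h^{-1}$ for small $\eta$.
\end{proof}

From now on $\eta$ is so small that Lemma \ref{bounds} applies and $G\geq\frac12$ on $\Sigma$. We record that
\begin{align}\label{id3}
\Delta V=-\frac1{4Wk},\qquad\nabla W=-\frac{4W}{k}B,\qquad\omega^2=-4k\Delta V .
\end{align}

\begin{lem}\label{integrals}
Let $\varphi\geq0$ be smooth on $M$ and let $\alpha,\gamma\in\mathbb R$. Then
\begin{align}
-\int_M(\alpha+3\gamma G)(\Delta V)\varphi&=\int_\Sigma(\alpha+\gamma G)\sqrt G\,\varphi-2\gamma\int_M\ip{B}{\nabla V}\varphi\nonumber\\
&\qquad+\int_M(\alpha+\gamma G)\ip{\nabla V}{\nabla\varphi},\label{flux}\\
-\int_M\ip{B}{\nabla V}\varphi&\geq\frac h6\int_\Sigma W\varphi+\frac43\int_M\frac{W|B|^2}{k}\varphi-\int_MW|B||\nabla\varphi|,\label{bochner}\\
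\frac14\int_M\frac\varphi k&\leq\int_\Sigma W\varphi+4\int_M\frac{W|B|}{k}\varphi+\int_MW|\nabla\varphi| .\label{trace}
\end{align}
\end{lem}

\begin{proof}
By \eqref{id1} and \eqref{id3},
\begin{align*}
\dv\big((\alpha+\gamma G)\nabla V\big)&=(\alpha+3\gamma G)\Delta V-2\gamma\ip{B}{\nabla V},\\
\dv(W\nabla V)&=-\frac1{4k}-\frac{4W}k\ip{B}{\nabla V}.
\end{align*}
Multiplying by $\varphi$ and integrating by parts gives \eqref{flux} and \eqref{trace}.

For \eqref{bochner}, let $\chi=WG(1-\frac23G)$, so that $0\leq\chi\leq W$. From \eqref{id1}, \eqref{id2} and \eqref{id3},
\begin{align*}
\chi\dv B&\leq2W\big(1-\tfrac23G\big)\Delta V\ip{B}{\nabla V},\\
\ip{\nabla\chi}{B}&=-\frac{4WG(1-\frac23G)}k|B|^2+2W\big(1-\tfrac43G\big)\big(\Delta V\ip{B}{\nabla V}-|B|^2\big).
\end{align*}
In the sum, the coefficient of $\ip{B}{\nabla V}$ is $4Wk\Delta V=-1$, and that of $|B|^2$ is $-(2-\frac23G)W/k$. Therefore
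\[
-\ip{B}{\nabla V}\geq\dv(\chi B)+\frac43\frac{W|B|^2}k .
\]
On $\Sigma$ we have $\chi\ip{B}{\nu}=HWG^2(1-\frac23G)\geq\frac h6W$, because $\frac12\leq G\leq1$. Multiplying by $\varphi$ and integrating by parts gives \eqref{bochner}.
\end{proof}

The last lemma of this section controls the component of a gradient in the direction $\nabla V$.

\begin{lem}\label{hardy}
Let $z\in C^\infty(M)$ satisfy $z_\nu=0$ on $\Sigma$, and put $Y=\nabla z$, $w=\ip{\nabla V}{Y}$ and $X=w/\sqrt{Wk^3}$. Then
\[
\int_M\frac{2+k}4X^2\leq2\int_M|X|\Big(\sqrt{W/k}\,|B||Y|+\sqrt{Wk}\,\|\nabla^2z\|\Big).
\]
\end{lem}

\begin{proof}
We have $\ip{\nabla V}{\nabla w}=w\Delta V-\ip{B}{Y}+\nabla^2z(\nabla V,\nabla V)$. Together with \eqref{id1} and \eqref{id3}, this gives
\[
\dv\Big(\frac{w^2}k\nabla V\Big)=-\frac{(2+k)w^2}{4Wk^3}-\frac{2w}{k^2}\ip{B}{w\nabla V+kY}+\frac{2w}k\nabla^2z(\nabla V,\nabla V).
\]
The left-hand side integrates to zero, since $w=0$ on $\Sigma$. The claim follows because $|w\nabla V+kY|\leq(G+k)|Y|=|Y|$.
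\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{S32}

In this section $C$ denotes a universal constant, which may change from line to line but does not depend on $n$, $(M,g)$, $\Lambda$ or $\eta$. We fix
\[
\Theta=\frac{n+1}n,\qquad\alpha=\frac{3\Theta}8,\qquad\gamma=\frac{4-\Theta}8,
\]
so that $\alpha+\gamma=\frac{3n+1}{4n}$ and $\frac58\leq2\gamma\leq\frac34$. Given a harmonic function $u\in C^\infty(M)$, write $u_V=\ip{\nabla V}{\nabla u}$ and define
\begin{gather}
S=\frac3{16}\Big(\frac yn\,g+\nabla V\otimes\xi+\xi\otimes\nabla V\Big),\label{Sdef}\\
\text{where}\quad y=\omega u-4\sqrt V\,u_V\quad\text{and}\quad\xi=\frac{u}{\sqrt V}\nabla V+4\sqrt V\,\nabla u .\nonumber
\end{gather}

\begin{lem}\label{tensor}
The tensors $S$ and $T=(\tr S)g-S$ satisfy
\begin{align}
\dv T&=\frac38\Big(\omega\nabla u-\frac{u_V}{\sqrt V}\nabla V\Big),\label{divT}\\
\frac83q(S)&\geq-(\alpha+3\gamma G)(\Delta V)u^2-C\big(|u||u_V|+V|\nabla u|^2\big).\label{qS}
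\end{align}
\end{lem}

\begin{proof}
Expanding \eqref{Sdef} gives $T=\frac3{16}(uT_0+T_1)$, where $\Psi=-\frac83V^{3/2}$ and
\[
T_0=\frac{(1+G)g-2\nabla V\otimes\nabla V}{\sqrt V},\qquad T_1=\nabla\Psi\otimes\nabla u+\nabla u\otimes\nabla\Psi-\ip{\nabla\Psi}{\nabla u}g .
\]
By \eqref{Veq},
\[
\dv T_0=-\frac2{\sqrt V}\Big(\Delta V+\frac k{4V}\Big)\nabla V=0,\qquad\Delta\Psi=\frac{1-3G}{\sqrt V}.
\]
Since $u$ is harmonic, $\dv T_1=(\Delta\Psi)\nabla u$. Thus $\dv T=\frac3{16}\big(T_0(\nabla u)+(\Delta\Psi)\nabla u\big)$, which is \eqref{divT}. Next,
\[
\frac83q(S)=\frac3{32}\Big(\Theta y^2+4y\ip{\nabla V}{\xi}-2\big(G|\xi|^2-\ip{\nabla V}{\xi}^2\big)\Big),
\]
and the three expressions on the right are
\begin{align*}
y^2&=\frac{k^2}Vu^2-8kuu_V+16Vu_V^2,\\
y\ip{\nabla V}{\xi}&=\frac{kG}Vu^2+4(k-G)uu_V-16Vu_V^2,\\
G|\xi|^2-\ip{\nabla V}{\xi}^2&=16V\big(G|\nabla u|^2-u_V^2\big).
\end{align*}
As $k/V=-4\Delta V$, the coefficient of $u^2$ in $\frac83q(S)$ is $-\frac38(\Theta k+4G)\Delta V=-(\alpha+3\gamma G)\Delta V$. This proves \eqref{qS}.
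\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ solve \eqref{steklov} with $\sigma=\sigma_1$, and let $u=f+c$ for a constant $c$. The coefficient of $c$ in $\tr S$ is $\frac3{16}(\Theta\omega+2G/\sqrt V)>0$, so we may choose $c=c(\eta)$ such that $\int_M\tr S=0$. Since $f$ has mean zero on $\Sigma$,
\begin{align}\label{shift}
\nabla u=\nabla f,\qquad\int_\Sigma u^2\geq\int_\Sigma f^2 .
\end{align}
Let $z,Y,N$ be as in Lemma \ref{reilly} and $w,X$ as in Lemma \ref{hardy}. Put $Z=\nabla u-\omega Y$ and $\delta=h^{-1/4}$, so that $\sqrt V\leq\sqrt W\leq\delta\leq1$. Define non-negative functions $\rho,D,\mu$ by
\[
\rho^2=\frac{u^2+|Y|^2}k,\qquad D^2=|Z|^2+|N|^2+X^2+W|B|^2\rho^2,\qquad\mu=\rho+\delta D,
\]
and set
\[
\mathcal E=\int_M\mu(D+\mu),\qquad\Gamma=\int_\Sigma W\big(u^2+|Y|^2\big).
\]
We will gain positive multiples of $\int_MD^2$ and $h\Gamma$, at the cost of a multiple of $\mathcal E$.

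\medskip
\noindent\emph{Step 1: pointwise estimates.} From the definitions, and from $\nabla u=Z+Y/\sqrt W$,
\begin{align}\label{p1}
|u|,|Y|\leq\sqrt k\,\rho\leq\mu,\qquad\sqrt W|\nabla u|\leq\mu,\qquad\frac{|w|}{\sqrt V}=\sqrt k\,|X|\leq D,\qquad|u_V|\leq2D .
\end{align}
By \eqref{Sdef},
\[
\|S\|\leq C\Big(\frac{|u|}{\sqrt V}+\sqrt V|\nabla u|\Big),\qquad|S(\nabla V,Y)|\leq C\Big(\frac{|u||w|}{\sqrt V}+\sqrt V|\nabla u||Y|\Big).
\]
Since $\nabla^2z=N-S$ and $V=Wk^2$, we deduce that
\begin{align}\label{p2}
\sqrt{Wk}\,\|\nabla^2z\|\leq C\mu,\qquad|\nabla^2z(\nabla V,Y)|\leq C\mu(D+\mu).
\end{align}
Consequently, both $\varphi=u^2$ and $\varphi=|Y|^2$ satisfy
\begin{align}\label{p3}
|\ip{\nabla V}{\nabla\varphi}|\leq C\mu(D+\mu),\qquad\sqrt W|\nabla\varphi|\leq C\rho\mu,\qquad W|B||\nabla\varphi|\leq C\mu D .
\end{align}

\medskip
\noindent\emph{Step 2: the main inequality.} On $\Sigma$ we have $w=0$, and so $|S(\nu,Y)|\leq\frac34\sqrt\eta\,|\nabla u||Y|$. Write $\mathcal B=4\sqrt\eta\int_\Sigma|\nabla u||Y|$. Multiplying \eqref{reillyineq} by $\frac83$ and using \eqref{divT}, we obtain
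\begin{align}\label{m1}
\frac83\int_\Sigma|Y|^2+\frac83\int_M\big(|N|^2+q(S)\big)\leq\int_M\Big(2\omega\ip{\nabla u}{Y}-\frac{2u_Vw}{\sqrt V}\Big)+\mathcal B .
\end{align}
By \eqref{qS}, and \eqref{flux} with $\varphi=u^2$,
\begin{align}\label{m2}
\frac83\int_Mq(S)\geq I-2\gamma\int_M\ip{B}{\nabla V}u^2-C\mathcal E,\qquad I:=\int_\Sigma(\alpha+\gamma G)\sqrt G\,u^2,
\end{align}
where the errors were estimated using \eqref{p1} and \eqref{p3}. Next apply \eqref{flux} to $\varphi=|Y|^2$, with $(4,-\frac43)$ in place of $(\alpha,\gamma)$. Since $\omega^2=-(4-4G)\Delta V$ and $(4-\frac43G)\sqrt G\leq\frac83$, this gives
\begin{align}\label{m3}
\frac83\int_\Sigma|Y|^2\geq\int_M\omega^2|Y|^2-\frac83\int_M\ip{B}{\nabla V}|Y|^2-C\mathcal E .
\end{align}
Insert \eqref{m2} and \eqref{m3} into \eqref{m1}, and use $2\omega\ip{\nabla u}{Y}-\omega^2|Y|^2=|\nabla u|^2-|Z|^2$. Then apply \eqref{bochner} and \eqref{p3} with
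\[
\varphi=2\gamma u^2+\frac83|Y|^2\geq\frac58u^2+\frac83|Y|^2 .
\]
As $\frac58\cdot\frac16>\frac1{10}$, the result is
\begin{align}\label{m4}
\int_M|\nabla u|^2+\mathcal B&\geq I+\frac h{10}\Gamma-C\mathcal E\nonumber\\
&\quad+\int_M\bigg(|Z|^2+\frac83|N|^2+\frac{2u_Vw}{\sqrt V}+\frac{W|B|^2}k\Big(\frac56u^2+\frac{32}9|Y|^2\Big)\bigg).
\end{align}

\medskip
\noindent\emph{Step 3: coercivity.} Put $s=\sqrt{W/k}\,|B||Y|$. Since $u_V=\ip{\nabla V}{Z}+\omega w$,
\[
\frac{2u_Vw}{\sqrt V}=2\sqrt k\,\ip{\nabla V}{Z}X+2k^2X^2\geq-\frac45|Z|^2+\Big(2k^2-\frac54k\Big)X^2 .
\]
Lemma \ref{hardy}, together with \eqref{p2} and $2|X|s\leq\frac13X^2+3s^2$, gives
\[
3\int_Ms^2\geq\int_M\Big(\frac16+\frac k4\Big)X^2-C\mathcal E .
\]
The last integral in \eqref{m4} is therefore at least
\[
\int_M\bigg(\frac15|Z|^2+\frac83|N|^2+\Big(2k^2-k+\frac16\Big)X^2+\frac{W|B|^2}k\Big(\frac56u^2+\frac59|Y|^2\Big)\bigg)-C\mathcal E .
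\]
Because $2k^2-k+\frac16\geq\frac1{24}$, we arrive at
\begin{align}\label{m5}
\int_M|\nabla u|^2+\mathcal B\geq I+\frac h{10}\Gamma+\frac1{24}\int_MD^2-C\mathcal E .
\end{align}

\medskip
\noindent\emph{Step 4: absorbing the error.} We have $\mu(D+\mu)\leq C(\delta D^2+\rho D+\rho^2)$. By Young's inequality, the term $C\mathcal E$ in \eqref{m5} is thus at most
\[
\Big(\frac1{48}+C\delta\Big)\int_MD^2+C\int_M\rho^2 .
\]
Now take $\varphi=u^2+|Y|^2$ in \eqref{trace}. Using $W|B|\rho^2\leq\delta\rho D$ and \eqref{p3}, we find that
\[
\frac14\int_M\rho^2\leq\Gamma+C\delta\int_M(\rho^2+D^2).
\]
If $\delta$ is below a universal threshold, then $\int_M\rho^2\leq8\Gamma+C\delta\int_MD^2$, and \eqref{m5} becomes
\[
\int_M|\nabla u|^2+\mathcal B\geq I+\Big(\frac h{10}-C\Big)\Gamma+\Big(\frac1{48}-C\delta\Big)\int_MD^2 .
\]
Recall that $\delta=h^{-1/4}$. Hence there is a universal $H_0\geq20$ such that $h\geq H_0$ implies
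\[
\int_M|\nabla u|^2+\mathcal B\geq I+\frac h{20}\Gamma .
\]
On $\Sigma$ we have $\sqrt\eta=k\sqrt W$, so $\mathcal B\leq\int_\Sigma\big(W|Y|^2+4k^2|\nabla u|^2\big)$. The term involving $Y$ is absorbed by $\frac h{20}\Gamma$. By \eqref{shift} and Lemma \ref{bounds},
\[
\int_M|\nabla f|^2+4\int_\Sigma k^2|\nabla f|^2\geq\Big(\min_\Sigma\big((\alpha+\gamma G)\sqrt G\big)+\frac h{2880\Lambda}\Big)\int_\Sigma f^2 .
\]
Finally let $\eta\to0$. Then $k\to0$ and $G\to1$ uniformly on $\Sigma$. Since $\int_M|\nabla f|^2=\sigma_1\int_\Sigma f^2$ and $\alpha+\gamma=\frac{3n+1}{4n}$, we obtain \eqref{mainineq} for $\kappa=1$. The general case follows by scaling.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}\label{S33}

The notation in this section is independent of that in Sections \ref{S31} and \ref{S32}. Our examples are thin solids of revolution whose cross-sections are long capped cylinders. The next lemma provides the length $a$ and the scale $b$ of these cylinders.

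\begin{lem}\label{profile}
Let $n\geq2$ and $\vartheta>0$. There exist $\ell>0$, even functions $a,b$ and a non-zero odd function $u$ on $[-\ell,\ell]$ such that:
\begin{enumerate}
\item $a^2$, $b$ and $u$ are smooth, $b>0$, $a>0$ on $(-\ell,\ell)$, and $a^2$ has simple zeros at $\pm\ell$,
\item $-a''+\lambda a\geq1$ on $(-\ell,\ell)$, where $\lambda=-(n-1)b''/b$,
\item $\int u'^2ab^{n-1}\,dx<\big(\frac{3n+1}{4n}+\vartheta\big)\int u^2b^{n-1}\,dx$.
\end{enumerate}
\end{lem}

\begin{proof}
For $|s|<\frac\pi2$ let $x(s)=\int_0^s\cos^{(n+1)/2}$, and regard
\[
b=\cos s,\qquad a_0=\frac{\cos^{n+1}s}{2n},\qquad u=\sin s
\]
as functions of $x$. Differentiating with respect to $x$ gives
\[
-a_0''=\frac{n+1}{2n}\Big(1-\frac{n-1}2\tan^2s\Big),\qquad\lambda a_0=\frac{n-1}{2n}\Big(1+\frac{n+1}2\tan^2s\Big),
\]
so $-a_0''+\lambda a_0=1$. Over the whole interval, an integration by parts yields
\begin{align}\label{quot}
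\frac{\int u'^2a_0b^{n-1}\,dx}{\int u^2b^{n-1}\,dx}=\frac1{2n}\cdot\frac{\int\cos^{(3n+3)/2}s\,ds}{\int\sin^2s\,\cos^{(3n-1)/2}s\,ds}=\frac{3n+1}{4n}.
\end{align}

It remains to round off the ends. Fix $0<x_0<x(\frac\pi2)$. Let $j=K\exp\big(-1/(|x|-x_0)\big)$ for $|x|>x_0$, and $j=0$ otherwise. Choose $x_1\in(x_0,x(\frac\pi2))$ so close to $x_0$ that $j''\geq2\lambda j$ on $[x_0,x_1]$; this condition does not involve $K>0$. Then choose $K$ so large that $j(x_1)>a_0(x_1)^2$. The function $a_0^2-j$ has negative derivative for $x>0$, so it has a unique positive zero $\ell\in(x_0,x_1)$, which is simple.

Put $a=\sqrt{a_0^2-j}$ on $[-\ell,\ell]$. Since $aa'=a_0a_0'-\frac12j'$, $a_0'j'\leq0$ and $a\leq a_0$, we have $a'^2\geq a_0'^2$. Therefore
\[
a(-a''+\lambda a)=a'^2-a_0'^2+a_0(-a_0''+\lambda a_0)+\tfrac12j''-\lambda j\geq a_0\geq a,
\]
which is property 2. Property 3 follows from \eqref{quot} by dominated convergence, once $x_0$ is close enough to $x(\frac\pi2)$.
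\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We may assume that $\vartheta<1$. Take $a,b,u$ from Lemma \ref{profile}. We will choose a small $t>0$, and then a small $\ep>0$. On $\mathbb R^n$ consider the cigar-shaped metric
\[
g_t=dr^2+t^2\tanh^2(r/t)\,g_{\mathbb S^{n-1}},
\]
which is smooth and has positive sectional curvature. Let
\[
\theta(r)=\tanh^{n-1}(r/t),\qquad m(r)=\frac1{\theta(r)}\int_0^r\theta,\qquad\psi(r)=\int_0^rm .
\]
Then $\psi$ is a smooth function of $r^2$, $\Delta_{g_t}\psi=1$ and $m'(0)=\frac1n$. Moreover $\int_0^r\theta\leq m(r)\leq r$, so $m(r)\to r$ uniformly as $t\to0$.

Put $\varrho=a/b$ and $p=\psi(\varrho)$. The function $p$ is smooth on $[-\ell,\ell]$ and has simple zeros at $\pm\ell$. The set
\[
M=\{r\leq\varrho(x)\}=\{\psi(r)\leq p(x)\}\subset[-\ell,\ell]\times\mathbb R^n
\]
is diffeomorphic to a closed ball, and we equip it with the metric
\[
g=L^2dx^2+\ep^2b^2g_t,\qquad L=1+\ep^2J(x)\psi(r),\qquad J=-nbb''-t .
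\]
The $O$-terms below are uniform on $M$ as $\ep\to0$ with $t$ fixed.

\medskip
\noindent\emph{Step 1: the Ricci curvature.} The slices $\{x=\text{const}\}$ have unit normal $e_0=L^{-1}\partial_x$ and are umbilic, with principal curvature $\beta=b'/(Lb)$. Let bars denote quantities intrinsic to a slice, and let $e$ be a unit vector tangent to it. The Gauss, Codazzi and Riccati equations give
\begin{align*}
\Ric_g(e_0,e_0)&=-ne_0(\beta)-n\beta^2-\frac{\bar\Delta L}L=-\frac{nb''}b-\frac J{b^2}+O(\ep^2)=\frac t{b^2}+O(\ep^2),\\
\Ric_g(e_0,e)&=-(n-1)e(\beta)=O(\ep),\\
\Ric_g(e,e)&=\overline{\Ric}(e,e)-e_0(\beta)-n\beta^2-\frac{\bar\nabla^2L(e,e)}L\geq c\ep^{-2}+O(1).
\end{align*}
Here and below, $c>0$ is independent of $\ep$. Thus $\Ric_g>0$ for small $\ep$.

\medskip
\noindent\emph{Step 2: the principal curvatures.} By continuity it suffices to work away from the two boundary points with $x=\pm\ell$. The defining function $\Phi=\psi-p$ satisfies
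\[
\nabla^2\Phi(e_0,e_0)=-p''+\frac{Jm^2}{b^2}+O(\ep^2),\qquad\nabla^2\Phi(e_0,\partial_r)=-\frac{mb'}b+O(\ep^2),
\]
and $\nabla^2\Phi=\nabla^2_{g_t}\psi+O(\ep^2)g_t$ on vectors tangent to a slice. By the $\mathrm O(n)$-symmetry, the principal directions of $\Sigma$ are those tangent to $\mathbb S^{n-1}$, together with
\[
\zeta=me_0+\frac{p'}L\partial_r .
\]
Note that $|\zeta|^2=m^2+O(\ep^2)$ and $|\nabla\Phi|=|\zeta|/(\ep b)$.

In the directions tangent to $\mathbb S^{n-1}$, the eigenvalue of $\nabla^2_{g_t}\psi$ is $m\theta'/((n-1)\theta)$, which has a positive lower bound on bounded sets. The corresponding $n-1$ principal curvatures are therefore at least $c/\ep$. The remaining one equals
\begin{align}\label{lastcurv}
\frac{\ep b\,(Q+O(\ep^2))}{|\zeta|^3},\qquad Q:=m^2\Big(-p''+\frac{Jm^2}{b^2}-\frac{2p'b'}b\Big)+p'^2m',
\end{align}
where $m$ and $m'$ are evaluated at $\varrho(x)$. The function $Q$ is continuous on $[-\ell,\ell]$, and $Q=p'^2/n>0$ at $\pm\ell$. In the interior, substituting $p'=m\varrho'$, $p''=m\varrho''+m'\varrho'^2$ and $a=b\varrho$ gives
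\[
bQ=m^3\Big(-a''+\lambda a+nb''(\varrho-m)-\frac{tm}b\Big).
\]
By property 2, for small $t$ we have the strict inequality $bQ>(1-\vartheta)m^3$ on the closed interval $[-\ell,\ell]$. Since $|\zeta|\to m$ uniformly as $\ep\to0$, the curvature in \eqref{lastcurv} is at least $(1-\vartheta)\ep$ for small $\ep$. Thus
\[
\kappa_i\geq\kappa:=(1-\vartheta)\ep\quad\text{for all }i,\qquad H\geq c/\ep .
\]

\medskip
\noindent\emph{Step 3: the eigenvalue.} The reflection $x\mapsto-x$ is an isometry, so $u(x)$ has mean zero on $\Sigma$. After integrating over $\mathbb S^{n-1}$ and removing a common constant, the volume element of $M$ is $L(\ep b)^n\theta(r)\,dr\,dx$, and the area element of $\Sigma$ is at least $L(\ep b)^{n-1}\theta(\varrho)\,dx$. Since $\theta\leq1$,
\[
\sigma_1\leq\ep\big(1+O(\ep^2)\big)\frac{\int u'^2ab^{n-1}\,dx}{\int u^2b^{n-1}\theta(\varrho)\,dx}.
\]
As $t\to0$, $\theta(\varrho)\to1$ boundedly on $(-\ell,\ell)$. By property 3, taking $t$ and then $\ep$ small enough gives
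\[
\frac{\sigma_1}\kappa<\frac1{1-\vartheta}\Big(\frac{3n+1}{4n}+\vartheta\Big)\qquad\text{and}\qquad\frac H\kappa\geq H_1 .
\]
Since $\vartheta$ is arbitrary, rescaling $g$ so that $\kappa=1$ completes the proof.
\end{proof}

\end{document}
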